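\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{nlem}[subsection]{Nodal Reduction Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\M}{\mathcal M}\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}\newcommand{\LL}{\mathcal L}
\newcommand{\B}{\mathcal B}\newcommand{\OO}{\mathcal O}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbf P}\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}\newcommand{\mm}{\mathfrak m}
\newcommand{\BG}{\mathrm BG}
\newcommand{\step}[1]{\smallskip\noindent{\sc #1}}
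\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\begin{center}
{\bf PROJECTIVE MODULI FOR FIBERED VARIETIES\\ OVER THE INTEGERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We work over a noetherian scheme $S$, with no restriction on its residue
characteristics.

\subsection{The problem}
Abramovich and Vistoli \cite{AV00} regard a surface fibered in stable pointed
curves as a map from its base curve to $\Mbar_{\gamma,\nu}$. They prove that
over $\QQ$ these surfaces and their degenerations form a complete stack with a
projective coarse moduli space. The theorem was extended to tame
Deligne--Mumford targets in \cite{AV02}, and to tame Artin targets in
\cite{AOV11}. In small characteristics $\Mbar_{\gamma,\nu}$ is usually not
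tame, and twisted stable maps to a wild stack need not have limits
\cite[\S1.3]{AOV11}. Do fibered surfaces nevertheless have a {\em projective}
moduli space over $\ZZ$?

Completeness is only a part of this question. In the tame case projectivity
follows from it at once, since the moduli space is finite over the Kontsevich
space of the coarse target. Wild ramification destroys this finiteness. For
instance, the quotient stacks of the curves $y^p-y=F(x)$ by $\ZZ/p$ have
arbitrarily many moduli, although each of them is a projective line with one
stacky point.

Projectivity is also what makes the construction repeatable. An inductive
passage to plurifibered varieties was proposed in \cite{AV00}: the moduli stack
of one stage serves as the target of the next, and so it must be polarized. In
characteristic $p$ it has nonreduced stabilizers, so we have to admit wild
Artin stacks as targets.

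\subsection{Projectivity of the space of stable maps}
Let $\M$ be any proper stack with finite diagonal whose coarse space carries an
ample line bundle $H$. We consider representable maps $\C\to\M$ from marked
nodal stacks, which may have stabilizers along whole components. Such a map is
stable if the log dualizing sheaf $\LL$ is ample relative to $\M$.

Our main result, Theorem \ref{main}, says that {\em the stack of stable maps is
again a proper stack with finite diagonal and projective coarse moduli space}.
We do not assume that $\M$ is tame, smooth, flat, or a global quotient.

The polarization is explicit. There is a class $\kappa_N$ whose degree on a
complete one-parameter family is $(\LL+NH)^2$.
\begin{itemize}
\item If $\M$ is Deligne--Mumford, then $\kappa_3$ is ample. The integer $3$
cannot be lowered.
\item If $2$ is invertible on $S$, then $\kappa_N$ is ample for large $N$.
\item In characteristic $2$ all the $\kappa_N$ may fail to be ample. A small
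perturbation by a second class $\mu$ is ample in every case.
\end{itemize}
This gives projective moduli spaces over $\ZZ$ for fibered surfaces (Corollary
\ref{surfaces}), and for plurifibered varieties of every dimension (Corollary
\ref{towers}).

\subsection{Our approach}
The first difficulty is to produce line bundles at all. A wild curve has
unbounded cohomology, and its coarse space does not commute with base change.
We construct an idempotent in the rational $K$-theory of compact complexes on
$\M$, and twist the determinant of cohomology by it.

Ampleness comes from a height estimate. We show that $\LL+NH$ is nef on every
complete one-parameter family. We then write the components of the generic
fiber as quotients of projective curves by finite flat groupoids, whose
equations have height at most a constant times $(\LL+NH)^2$.

The argument requires completeness of the moduli stack. Having no published
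reference for it, we prove it in Sections \ref{sec:red}, \ref{sec:val} and
\ref{sec:bdd}.

\subsection{Comparison with earlier work}
The closest result is \cite[Theorem 4.3]{AOV11}; for tame targets the stack
constructed there is open and closed in ours. Particular moduli of wild covers
are compactified in \cite{AR}, \cite{Hip} and \cite{Tem26}. Sources with
generic stabilizers occur in characteristic zero in \cite{CMU}.

Taking limits by normalizing the target is the method of Alexeev--Knutson
\cite{AK} and Lieblich \cite{Lie}. For Deligne--Mumford targets, nodal
reduction can also be deduced from Temkin's stable modification theorem
\cite{Tem10}. Our proof adapts the analysis of discs and annuli of
Bosch--L\"utkebohmert \cite{BL} and van der Put \cite{vdP}, including the
latter's use of maximally complete fields.

Proving projectivity by the Nakai--Moishezon criterion goes back to Koll\'ar
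\cite{Kol90}, and Cornalba \cite{Cor} used a class of type $\kappa$ for maps to
complex varieties. Our idempotent is modeled on the geometric part of
equivariant $K$-theory \cite{VV}. The construction of small sections is the
function field form of the argument with successive minima in \cite{Zh}.

\section{Stable maps: definitions}

\subsection{Conventions}\label{conv}
From now on $\M$ is a proper algebraic stack over $S$ with finite diagonal, $M$
is its coarse space, and $H$ is an $S$-ample line bundle on $M$. A {\em chart}
is a smooth morphism from a scheme. We write line bundles additively and omit
obvious pullbacks. The order of a finite flat group scheme $G$ is $|G|$.

\'Etale locally on $M$, the stack $\M$ has a finite flat cover by a scheme
\cite{KM}. Taking norms of local trivializations along these covers gives an
integer $m_0>0$ with the following property: if $L$ is a line bundle on a stack
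representable and proper over some $\M_T$, then $m_0L$ descends to its coarse
space.

Intersection numbers on an integral proper stack with finite diagonal are
computed on a finite cover by an integral scheme, and divided by the degree of
the cover. They extend additively to reduced stacks.

\subsection{Nodes}
A {\em curve} over an algebraically closed field is a reduced stack $\C$ of
finite type and pure dimension one, with finite diagonal. Its normalization
$\tilde\C$ is smooth. A closed point with its reduced structure is a gerbe
$\N=\BG$. Let $\tilde\N\subset\tilde\C$ be its reduced preimage. We call $\N$ a
{\em node} if $\tilde\N\to\N$ has degree two and, near $\N$, the sequence
\begin{equation}\label{pinch}
0\to\OO_\C\to\OO_{\tilde\C}\oplus\OO_\N\to\OO_{\tilde\N}\to0
\end{equation}
is exact. Equivalently, at the generic points of the preimage of $\N$ in a
chart, the tangent cone is defined by a reduced binary quadratic form; compare
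\cite[1.41]{Kol13}.

The node is {\em split} if $\tilde\N$ is disconnected, and {\em inseparable} if
$\tilde\N\to\N$ is not \'etale. Inseparable nodes require characteristic $2$
and a nonreduced stabilizer. A curve is {\em nodal} if its singular points are
nodes. Its charts then have hypersurface singularities, and $\omega_\C$ pulls
back to $\omega_{\tilde\C}+\sum\tilde\N$. Here $\omega_\C$ is the line bundle
given on a chart $U$ by $\omega_U-\det\Omega_{U/\C}$.

\begin{lem}\label{open}
Let $\C\to T$ be flat and finitely presented, with finite diagonal and fibers
of pure dimension one. The locus in $\C$ where the geometric fibers are nodal
curves is open.
\end{lem}

\begin{proof}
We may restrict to the open locus where the geometric fibers of a chart $U$ are
reduced with at worst hypersurface singularities. Locally $U=\{F=0\}$ in a
smooth $T$-scheme. For a geometric point $u$, let $\mathfrak n$ be its maximal
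ideal in the ambient fiber. Let $J\subset U$ be the locus where
\[F\in(y^2,x^3)+y\mathfrak n^2+\mathfrak n^4\]
for some $x,y$ independent in $\mathfrak n/\mathfrak n^2$. This ideal depends
only on the flag $\langle y\rangle\subset\langle x,y\rangle$ in
$\mathfrak n/\mathfrak n^2$. Flag varieties are proper, so $J$ is closed.

Smooth points are not in $J$. The preimage of a singular point of a geometric
fiber of $\C$ is smooth, say $\{x=y=0\}$, and $F\equiv Q(x,y)$ modulo
$(x,y)^3$, where $Q$ is a quadratic form with coefficients on this preimage.
Work at a general point, and change coordinates and the equation. If the
singularity is not a node, then $Q$ is $0$ or $y^2$, and the point lies in $J$.
At a node, either $Q$ is nondegenerate, or the characteristic is $2$ and
$Q=y^2+sx^2$ for a further coordinate $s$. In neither case does the point lie
in $J$. So the required locus is the image of $U\smallsetminus J$.
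\end{proof}

\begin{dfn}
A {\em prestable map} over $T$ consists of:
\begin{enumerate}
\item a proper, flat, finitely presented stack $\pi:\C\to T$ whose geometric
fibers are connected nodal curves;
\item disjoint closed substacks $\Sigma_1,\dots,\Sigma_n$ of the smooth locus,
which are gerbes over $T$;
\item a representable morphism $f:\C\to\M_T$.
\end{enumerate}
Put $\Sigma=\sum\Sigma_i$ and $\LL=\omega_{\C/T}+\Sigma$. The map is
{\em stable} if $\LL$ is $f$-ample. Equivalently, $\LL$ has positive degree on
each component of a geometric fiber that is contracted in $M$. The {\em genus}
$g$ and the {\em degree} $d$ are the rational numbers defined on the fibers by
$\deg\LL=2g-2+n$ and $\deg H=d$.
\end{dfn}

Since $f$ is representable, these objects form an ordinary groupoid. The
numbers $g$ and $d$ are locally constant. Indeed, over a discrete valuation
ring $\C$ is regular at the generic points of the special fiber. A finite cover
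of a component of $\C$ by an integral scheme is flat at these points, so it has
the same degree over both fibers.

\subsection{Pinching}\label{pinching}
Let $\tilde\C$ be a disjoint union of prestable maps over a noetherian scheme
$T$, and let $\tilde\N$ be a union of markings. Let $\tilde\N\to\N$ be a flat
$\M_T$-morphism of degree two, where $\N$ is a disjoint union of gerbes over
$T$ and is finite over $\M_T$.

Over each chart of $\M_T$ the pushout of $\tilde\C\leftarrow\tilde\N\to\N$
exists, and it commutes with flat base change \cite[Theorem 38]{Kol12}. It thus
descends to a stack $\C$, proper and representable over $\M_T$. By
\eqref{pinch}, $\C$ is flat over $T$ and its formation commutes with base
change. If its geometric fibers are connected, it is a prestable map. It is
stable exactly when the pieces of $\tilde\C$ are.

\subsection{Extending gerbes}\label{gerbes}
Let $T$ be a Dedekind scheme or the spectrum of a valuation ring, with function
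field $K$. Let $\xi\in\M(T)$, and let $G_K\subset\Aut(\xi_K)$ be a subgroup
scheme. Its closure $G\subset\Aut(\xi)$ is finite and flat. The stack $\BG$ is
smooth over $T$ and finite over $\M_T$. Hence it is the normalization of $\M_T$
in $\BG_K$.

\section{The nodal reduction lemma}\label{sec:red}

\begin{nlem}\label{reduction}
Let $R$ be a complete discrete valuation ring over $S$ with algebraically
closed residue field. A prestable map with smooth source over the fraction
field of $R$ extends to a prestable map over a finite extension of $R$.
\end{nlem}

\begin{proof}
\step{Step 1: enlarging the field.}
Embed the fraction field in an algebraically closed, spherically complete
valued field $K$ with $|K^\times|=\mathbf R_{>0}$. Let $(V,\mm,k)$ be its
valuation ring. It suffices to extend the map over $V$. Indeed, the extension
and the identification of its generic fiber descend to a finitely generated
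$R$-subalgebra of $V$. This algebra is faithfully flat over $R$, so it has a
point in a finite extension of $R$.

\step{Step 2: models.}
Choose a nonconstant function $z:\C_K\to\PP^1_K$. Then
$\C_K\to\PP^1_K\times\M_K$ is finite. Let $P$ be a flat finitely presented
$V$-scheme whose generic fiber is open in $\PP^1_K$. Denote by $\X(P)$ the
normalization of $P\times_V\M_V$ in $z^{-1}(P_K)$.

We use the reduced fiber theorem (\cite{BLR95}, \cite[Theorem 3.5.5]{Tem10}) in
this form: if a flat finitely generated $V$-algebra has reduced generic fiber,
then its integral closure in that fiber is finite over it and has reduced
special fiber. Thus $\X(P)$ is flat and finitely presented over $V$, and its
special fiber is a curve.

Call a closed point of $P_k$ {\em good} if, above it, $\X(P)_k$ is nodal and
the closures of the markings are disjoint gerbes in the smooth locus. This
depends only on the local ring. All but finitely many closed points are good.
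We must find a proper $P$ on which all of them are.

To the open disc $|z-a|<|\rho|$ we attach the local ring of $V[(z-a)/\rho]$ at
the origin of the special fiber. To the annulus $|\rho'|<|z-a|<|\rho|$ we
attach that of $V[(z-a)/\rho,\rho'/(z-a)]$ at the node. We can therefore speak
of good discs and good annuli.

\step{Step 3: thin annuli and small discs.} We claim:
\begin{enumerate}
\item[(a)] the annulus $|\tau|<|z|<1$ is good for all $|\tau|$ close to $1$;
\item[(b)] the disc $|z|<|\tau|$ is good for all $|\tau|$ close to $0$.
\end{enumerate}
As $z$ was arbitrary, the same will hold for $(z-a)/\rho$ and its inverse. We
treat the two cases together, saying ``eventually'' for either limit.

Let $\Spec A\to\X(\Spec V[z])$ be a surjective chart of relative dimension $r$.
Set
\[
\begin{array}{llll}
\text{(a)}& z_\tau=\tau/z,& A'=A[1/z],& J=\mm A';\\
\text{(b)}& z_\tau=z/\tau,& A'=A_K,& J=\sqrt{zA'}.
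\end{array}
\]
The integral closure $A_\tau$ of $A[z_\tau]$ in $A'$ gives a chart of
$\X(\Spec V[z,z_\tau])$. The rings $A[z_\tau]$ increase toward the limit, with
union $A+\mm A'$ in case (a) and $A+zA'$ in case (b). Hence
$A_\infty=\bigcup A_\tau$ is the preimage in $A'$ of the integral closure
$\bar A$ of $A$ in $A'/J$. Note that $J=\mm J\subset\mm A_\infty$.

Every point of $\Spec\bar A/(\mm,z)$ has a neighborhood $h\ne0$, with
$h\in A_\infty$, on which there are $s_1,\dots,s_r,w\in(A_\infty)_h$ and a unit
$\epsilon\in(A_\infty)_h$ such that $z=\epsilon w^j$ for some $j\geq1$, and
\begin{enumerate}
\item[(a)] $\bar A_h$ is \'etale over $k[s,w]$;
\item[(b)] $\bar A_h$ is \'etale over $V[s]$, and $J_h=wA'_h$.
\end{enumerate}
In case (a), $\bar A$ is a chart of the normalized special fiber near $z=0$. So
such elements exist modulo $J$, and we lift them. Since $J=zJ$, we get
$\epsilon w^j\in z(1+J_h)$. Invert $\epsilon$ and the factor from $1+J_h$, and
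absorb the latter in $\epsilon$.

In case (b), \ref{gerbes} shows that $\bar A$ is a chart of a disjoint union of
stacks $\BG$ over $V$, one for each zero of $z$. In particular it is smooth
over $V$. The module $J/J^2$ is given by characters of the groups $G_K$. These
extend to $G$, since a homomorphism from the finite $V$-algebra $\OO(G)^\vee$
to $K$ takes values in $V$. So $J/J^2$ is locally generated, on $\Spec\bar A$,
by one element $w$. After inverting an element of $1+J_h$, this $w$ generates
$J_h$. Write $z=\epsilon w^j$ with $\epsilon$ invertible modulo $J$. We may
assume that $\bar A_h$ is connected with irreducible special fiber. Then every
unit of its generic fiber is a constant times a unit of $\bar A_h$. Rescaling
$w$ and inverting another element of $1+J_h$ makes $\epsilon$ a unit of
$(A_\infty)_h$.

Finitely many such $h$ generate the unit ideal together with $\mm$ and $z$.
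This holds in $A_\infty$, hence eventually in $A_\tau$. So we may fix one $h$.
Choose a finitely generated $V$-subalgebra $B_0\subset(A_\infty)_h$ which
contains $A,h^{\pm1},s,w,\epsilon^{\pm1}$ and surjects onto $\bar A_h$. Take
$\sigma$ with $\sigma^j=\tau$. Put $w_\sigma=\sigma/w$ in case (a) and
$w_\sigma=w/\sigma$ in case (b), and let $B_\sigma=B_0[w_\sigma]$. Eventually
\[A[z_\tau]_h\subset B_\sigma\subset(A_\tau)_h.\]

The kernel of $B_0\otimes k\to\bar A_h\otimes k$ is generated by finitely many
elements of $J_h$. Now $J_h$ is $\mm B_0[1/w]$ in case (a) and $wB_0\otimes K$
in case (b), so these elements eventually lie in $\mm B_\sigma$. Then
$B_\sigma\otimes k$ is a quotient of $(\bar A_h\otimes k)[w_\sigma]$. Thus,
along the special fiber, $B_\sigma$ is unramified over the normal domain
\[
\text{(a)}\quad V[s,w,w_\sigma]/(ww_\sigma-\sigma),\qquad
\text{(b)}\quad V[s,w_\sigma].
\]
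The ring $B_\sigma$ is flat over $V$ and its generic fiber has pure dimension
$r+1$, so the maps of local rings are injective. An unramified map to a normal
scheme with this property is \'etale \cite[18.10.1]{EGA}.

It follows that $B_\sigma$ is normal, and so equals $(A_\tau)_h$. Its special
fiber has normal crossings in case (a), and is smooth in case (b). A thin
annulus contains no marking. A small disc contains only markings with $z=0$,
and their closures are disjoint gerbes because $B_\sigma\to\bar A_h$ is
surjective. The claim follows.

\step{Step 4: conclusion.}
Call an open disc {\em resolvable} if some flat proper modification, which is
an isomorphism away from the attached closed point, has only good points above
that point. Good discs are resolvable.

Suppose that $D$ is not resolvable and contains a closed disc $D'$ for which
the annulus $D\smallsetminus D'$ is good. The blowup associated with $D'$
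replaces the point of $D$ by the node of this annulus and the points of the
maximal open subdiscs of $D'$. Almost all of these are good, and modifications
at different points can be performed independently. Therefore some maximal open
subdisc of $D'$ is not resolvable.

If nonresolvable discs exist, choose a maximal chain of them. By spherical
completeness its members have a common center $a$. Let $\rho$ be the infimum of
their radii. By (b), $\rho>0$. If $\rho$ is attained, apply (a) just inside the
boundary of the smallest disc. If it is not attained, apply (a) just outside
the closed disc of radius $\rho$. In either case the preceding paragraph gives
a nonresolvable disc strictly smaller than every member of the chain. This is a
contradiction.

So all discs are resolvable. Resolving the finitely many bad points of
$\PP^1_V$ gives the required $P$.
\end{proof}

\section{Natural line bundles}

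Let $\X$ be a noetherian stack with quasi-finite separated diagonal. Write
$K(\X)$ for the rational Grothendieck ring of perfect complexes, and $K^c(\X)$
for the rational Grothendieck group of compact objects of $D_{qc}(\X)$. We
recall some facts from \cite[Theorem A and \S\S3--4]{HR}.

Compact complexes are perfect. They are preserved by duals, by tensor products
with perfect complexes, by representable pullback, and by finite flat
pushforward. If $P$ is compact, then $R\Gamma(P\otimes-)$ has finite
cohomological dimension and commutes with direct sums. Finally, Thomason's
localization theorem holds: if the class of a compact complex on an open
substack is the restriction of an integral compact class $\alpha$, then the
complex extends to a compact complex of class $\alpha$.

\begin{dfn}
A class $x\in K^c(\X)$ of rank one is {\em geometric} if, for every separated
schematic morphism $\mathcal Y\to\X$ with noetherian source and every
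$y\in K(\mathcal Y)$ of rank zero, we have $xy^m=0$ in $K^c(\mathcal Y)$ for
large $m$.
\end{dfn}

\begin{lem}\label{idem}
There is a unique geometric idempotent $e\in K^c(\M)$. Let $G$ be a finite flat
group scheme over a separated noetherian scheme $T$, with
$T\xrightarrow{\sigma}\BG\xrightarrow{\pi}T$, and let $\BG\to\M_T$ be finite.
Then for $v\in K(\BG)$,
\begin{equation}\label{BG}
\pi_*(ev)=\sigma^*v\cdot[\OO_G]^{-1}.
\end{equation}
\end{lem}

\begin{proof}
On a noetherian scheme classes of rank zero are nilpotent, so $1$ is geometric.
If $p$ is finite flat of degree $b$ and $x$ is geometric, then so is $p_*x/b$,
by base change and the projection formula.

For geometric $x$ and large $m$ put
\[x^\natural=x\sum_{i<m}(1-x)^i,\qquad\text{so that}\quad
1-x^\natural=(1-x)^m.\]
This class is geometric. If $x_1$ and $x_2$ are geometric, then
$x_1^\natural(1-x_2^\natural)=0$, and by symmetry
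$x_1^\natural=x_1^\natural x_2^\natural=x_2^\natural$. So a stack with a
geometric class has a unique geometric idempotent.

Suppose that $\X$ is the union of two open substacks with geometric
idempotents. These agree on the intersection. Clear denominators and represent
the first by a compact complex. By localization, its restriction to the
intersection extends to a complex representing the second. Gluing gives
$x\in K^c(\X)$ which restricts to both idempotents. For $y$ as in the
definition and $m$ large, $xy^m$ vanishes on both open sets. By localization
again, a multiple of it has two representatives with disjoint supports. Its
square is therefore zero, and $x^2$ is geometric.

Thus the existence of a geometric class is Zariski local, and it descends along
finite flat covers. Every \'etale cover of an affine scheme is refined by a
Zariski cover of a finite locally free cover \cite[Tag 02LH]{St}. So existence
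is \'etale local on $M$, and it follows from \ref{conv}.

On $\BG$ we have $e=x^\natural$ with $x=\sigma_*1/|G|$. Write $e=xu$ as above.
Then $\sigma^*u$ is the inverse of $\sigma^*x=[\OO_G]/|G|$, and
$\pi_*(ev)=\sigma^*(uv)/|G|$. This is \eqref{BG}.
\end{proof}

\subsection{The classes $\kappa_N$ and $\mu$}
Let $T$ be noetherian, and let $\pi:\X\to T$ be proper, flat, and representable
over $\M_T$. For $P$ compact on $\M$, the complex $R\pi_*(P\otimes L)$ is
bounded and coherent for every line bundle $L$. It satisfies the projection
formula, because $R\pi_*(P\otimes-)$ commutes with direct sums. By flatness it
is then perfect and commutes with base change. We obtain classes
\[\delta(L)=\det R\pi_*(e\otimes L)\in\operatorname{Pic}(T)_\QQ.\]
Put $\mu(\X)=\delta(0)$. For a stable map and an integer $N$ put
\[
\mu=\mu(\C),\qquad
\kappa_N=m_0^{-2}\bigl(\delta(2L)-2\delta(L)+\delta(0)\bigr),
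\quad L=m_0(\LL+NH).
\]

\begin{lem}\label{degrees}
Let $B$ be a smooth projective curve over an algebraically closed field. For a
stable map over $B$ we have $\deg\kappa_N=(\LL+NH)^2$. For $\BG$ finite over
$\M_B$ we have $\deg\mu(\BG)=-\deg\OO_G/|G|^2$.
\end{lem}

\begin{proof}
The second formula follows from \eqref{BG}. For the first, $L$ comes from the
coarse space of $\C$, which is projective. Write it in two ways as a difference
of general very ample divisors. Then $(1-[L])^2$ becomes a signed sum of
structure sheaves of zero-dimensional complete intersections in $\C$. Filter
such a sheaf by representations $V_i$ of stabilizers $G_i$. By \eqref{BG} it
contributes $\sum\dim V_i/|G_i|$ to the degree, and this is the intersection
number of the two divisors.
\end{proof}

\section{The stack of stable maps}

Let $\W=\W_{g,n}(\M,d)$ be the category of $n$-marked stable maps of genus $g$
and degree $d$. We call a rational line bundle on $\W$ {\em ample} if a
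positive multiple descends to an $S$-ample line bundle on the coarse space.

\begin{thm}\label{main}
Let $\M$ be a proper algebraic stack with finite diagonal over a noetherian
scheme $S$, and let $H$ be an $S$-ample line bundle on its coarse space.
\begin{enumerate}
\item $\W_{g,n}(\M,d)$ is a proper algebraic stack over $S$ with finite
diagonal, and its coarse moduli space is projective over $S$.
\item There is an integer $N_0$, depending only on $(\M,H)$, such that for each
$N\ge N_0$ the class $\kappa_N-\varepsilon\mu$ is ample for all sufficiently
small rational $\varepsilon>0$.
\item If $2$ is invertible on $S$, or if $\M$ is Deligne--Mumford, then
$\kappa_N$ itself is ample for $N\ge N_0$. In the Deligne--Mumford case one can
take $N_0=3$.
\end{enumerate}
\end{thm}

The proof runs through Section \ref{sec:proj}. Here we show that $\W$ is
algebraic, locally of finite type, and has affine diagonal.

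On a separated, finitely presented stack, the flat families of coherent sheaves
with proper support form an algebraic stack with affine diagonal, and the Quot
functors are separated algebraic spaces. Both are locally of finite
presentation (\cite[Theorem 8.1, Corollary 8.2]{Hall}; see also \cite{Lie}).

Being prestable is an open condition on a proper flat family with flat closed
substacks. For nodality this is Lemma \ref{open}, and geometric connectedness
is open because the fibers are reduced. If one fiber of a flat closed substack
is a gerbe, then nearby it is smooth with connected zero-dimensional fibers.
Its local sections are flat by the fiberwise criterion, so it is a gerbe.

Let $\W^{(m)}\subset\W$ be the subcategory where $m\LL$ is $f$-very ample and
$R^1f_*(m\LL)=0$. It is open, and these subcategories cover $\W$. Since $f$ is
representable with fibers of dimension at most one, on $\W^{(m)}$ the sheaf
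$f_*(m\LL)$ is flat over the base and commutes with base change. So an object
of $\W^{(m)}(T)$ is equivalent to the following data:
\begin{enumerate}
\item a $T$-flat finitely presented sheaf $\mathcal V$ on $\M_T$;
\item $T$-flat closed substacks $\Sigma_i\subset\C\subset\PP(\mathcal V)$,
subject to the open conditions that they form a prestable map of genus $g$ and
degree $d$, that $R^1f_*\OO(1)=0$, and that $\mathcal V\to f_*\OO(1)$ is an
isomorphism;
\item an isomorphism $\OO_\C(1)\simeq m\LL$.
\end{enumerate}
The second and third choices are representable, separated, and locally of
finite presentation over the first. This proves the assertion.

\section{The weak valuative criterion}\label{sec:val}

\begin{lem}\label{lc}
Let $\C$ be prestable over an excellent discrete valuation ring with
algebraically closed residue field $k$. Let $W$ be the local scheme of a chart
at a point of codimension two on the special fiber. Let $\tilde W$ be its
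normalization, with conductor $D$. Then $(\tilde W,D+\Sigma+\tilde W_k)$ is log
canonical. If the generic fiber is smooth, then $\C$ is normal and
$\QQ$-factorial.
\end{lem}

\begin{proof}
The divisor $\tilde W_k$ is reduced and has the same normalization as $W_k$.
The log canonical class of the pair is the pullback of $\omega_W+\Sigma+W_k$.
Its different on that normalization is therefore the sum of $\Sigma_k$ and the
conductor of $W_k$, which is reduced. By inversion of adjunction for excellent
surfaces \cite[Theorem 5.1]{Tan}, a pair is log canonical along a reduced
boundary curve when this different has coefficients at most one.

If the generic fiber is smooth, then $W$ is normal. Removing the Cartier
divisor $W_k$ from the boundary raises the discrepancies over the closed point
by at least one. So $W$ is a klt surface, and hence $\QQ$-factorial
\cite[Corollary 4.11]{Tan}. The locus where a divisor on $\C$ fails to be
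Cartier is a closed substack, so it is detected in codimension two.
\end{proof}

\begin{prp}\label{val}
Let $R$ be as in Lemma \ref{reduction}, with fraction field $K$. An isomorphism
between the generic fibers of two stable maps over $R$ extends uniquely. Every
stable map over $K$ extends to a stable map over a finite extension of $R$.
\end{prp}

\begin{proof}
Let $\varpi$ be a uniformizer and $k$ the residue field.

\step{Step 1: uniqueness.}
Let $\C_1,\C_2$ be the two maps, and let $Y_1,Y_2$ be their pullbacks to an
affine chart $U$ of $\M_R$. By stability
$Y_i=\Proj\bigoplus_m H^0(Y_i,m\LL)$. It suffices to show that these graded
rings agree inside the ring of the generic fiber. On both sides $\LL$ differs
from $\omega_{Y_i/R}+\Sigma$ by the same line bundle from $U$.

Take $\theta\in H^0(Y_1,m\LL)$. A generic point $\eta$ of $(Y_2)_k$ defines a
divisorial valuation with uniformizer $\varpi$. Its center on $Y_1$ is a
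generic point of the preimage of a closed substack of $\C_1$, so it has
codimension at most two. By Lemma \ref{lc}, $\theta/\varpi^m$ has a pole of
order at most $m$ at $\eta$. Thus $\theta$ is regular at every such $\eta$. As
$(Y_2)_k$ is reduced, $\theta$ is regular on $Y_2$. Now exchange the indices.

\step{Step 2: smooth generic fiber.}
Let $\C$ be a prestable extension given by Lemma \ref{reduction}. Suppose that
a component $\E\subset\C_k$ is contracted in $M$ and has $\LL\cdot\E\le0$. It
is not the whole fiber, since the generic fiber is stable. We shall contract
$\E$ and obtain another prestable map. After finitely many such contractions
the map is stable.

The coarse space $X$ of $\C$ is a normal projective curve over $R$. Over a
henselian base any proper subset of the components of its special fiber can be
contracted \cite[6.7, Proposition 4]{BLR90}. Let $X\to X'$ contract the image
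of $\E$, and let $\C\to\C'$ be the Stein factorization of
$\C\to X'\times_R\M_R$. It sends $\E$ to a point and is an isomorphism
elsewhere.

Let $W$ be the local scheme of a chart of $\C'$ at a generic point of the
preimage of this point, and put $Y=\C\times_{\C'}W$. Then $Y_k=E\cup F$, where
$E$, the preimage of $\E$, is a connected reduced projective curve, and $F$ is
finite over $W$. The scheme $\Delta=E\cap F$ is nonempty and consists of nodes
with two branches. So $\Delta$ is reduced, and $F$ is regular with closed
points $\Delta$. Computing degrees over the field $k'=H^0(\OO_E)$, adjunction
gives
\[0\ge\deg_E\LL=2h^1(\OO_E)-2+\deg\Delta+\deg\Sigma|_E.\]
Hence $h^1(\OO_E)=0$ and $\deg\Delta+\deg\Sigma|_E\le2$.

The sequence $0\to\OO_{Y_k}\to\OO_E\oplus\OO_F\to\OO_\Delta\to0$ now gives
$H^1(\OO_{Y_k})=0$. By Nakayama's lemma $H^1(\OO_Y)=0$, and therefore
\[\OO(W_k)=H^0(\OO_{Y_k})=\OO(F)\times_{\OO(\Delta)}k'.\]
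This ring is regular if $\deg\Delta=1$, and it is a node if $\deg\Delta=2$. If
$\Sigma$ meets $\E$, we are in the first case and $\Sigma|_E=\Spec k'$. The
finite map $\Sigma\to\C'$ is then a closed immersion into the smooth locus. So
$\C'$ is prestable.

\step{Step 3: nodal generic fiber.}
After a finite extension, $\C_K$ is obtained by pinching smooth stable maps
along some $\tilde\N_K\to\N_K$. Extend them by Step 2, counting the components
of $\tilde\N_K$ as markings. After a further extension, \ref{gerbes} shows that
the normalization $\N$ of $\M_R$ in $\N_K$ is a disjoint union of gerbes. Since
$\tilde\N$ is normal and finite over $\M_R$, it maps to $\N$. This map is flat
by the fiberwise criterion, so it has degree two. Now apply \ref{pinching}.
\end{proof}

\section{Boundedness}\label{sec:bdd}

There is a finite surjective morphism $q:Z\to\M$ from a scheme
\cite[Theorem 2.7]{EHKV}. Let $b_0$ bound the degrees of its fibers. Both $Z$
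and $Z_1=Z\times_\M Z$ are finite over $M$. Fix $c>0$ such that, relative to
$S$, the bundle $cH$ is very ample on both, and
$q^*q_*\OO_Z\otimes\OO(cH)$ is globally generated.

\begin{lem}\label{cover}
Let $\X$ be a normal integral proper stack of dimension one or two over an
algebraically closed field, representable over $\M$, with projective coarse
space. Let $p:Y\to\X$ be the normalization of a dominating reduced component of
$\X\times_\M Z$. Let $b\le b_0$ be its degree, and put $\B=p^*p_*\OO_Y$.

Then the Weil class $\det\B+bcH$ is effective. Let $\xi$ be a nef class on
$\X$, or $\xi=1$ in dimension one. Then
\begin{equation}\label{RH}
(K_Y\cdot\xi)_Y=b\,(K_\X\cdot\xi)_\X-\tfrac2b(\det\B\cdot\xi)_Y
\le b\,\bigl((K_\X+2cH)\cdot\xi\bigr)_\X .
\end{equation}
If $\M$ is Deligne--Mumford, the inequality between the outer terms also holds
with $c$ replaced by $0$, with $Y$ replaced by the coarse space of $\X$, and
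with $b$ replaced by the order of the generic stabilizer.
\end{lem}

\begin{proof}
The map $p$ is flat in codimension one. The pullback of $q^*q_*\OO_Z$ maps
generically onto $\B$, which gives the first assertion. In codimension one,
duality gives $p_*\omega_{Y/\X}=(p_*\OO_Y)^\vee$. So the norm of
$\omega_{Y/\X}$ is $-2\det p_*\OO_Y$, and \eqref{RH} follows. A
Deligne--Mumford $\X$ is generically \'etale over its coarse space, so the
difference of the canonical classes is effective.
\end{proof}

Put $t_0=2$ if $\M$ is Deligne--Mumford, and $t_0=2c+2$ otherwise. Let
$N_0=t_0+1$. From now on we fix $N\ge N_0$ and write
\[\A=\LL+NH,\qquad\kappa=\kappa_N.\]

\subsection{Numerical bounds}\label{bounds}
Consider a geometric point of $\W$ and a component $\E$ of its normalization.
The {\em special points} of $\E$ are the markings and the preimages of the
nodes. Lemma \ref{cover} gives $\deg(\omega_\E+(t_0-2)H)\ge-2/b$. If $\E$ is
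not contracted in $M$, then $H\cdot\E\ge1/b$. Together with stability, this
shows that $\LL+tH$ is positive on every component when $t>t_0$.

In particular $\A\cdot\E\ge1/b_0$. As the total degree of $\A$ is fixed, the
number of components is bounded, and so are $\A\cdot\E$ and $H\cdot\E$. A
special point has degree at least $1/b_0$, and $\deg\omega_\E$ is bounded
below. So the number of special points and $\deg\omega_\E$ are bounded too. All
these degrees have bounded denominators. Finally \eqref{RH} bounds the genus of
the cover $Y\to\E$ and the degree of $\B$. Fix an integer $m$ greater than
twice the genus of every such $Y$.

\subsection{Presentations}\label{pres}
A basis of $H^0(Y,m\A)$ embeds $Y$ in some $\PP^s$, with $s$ bounded. The cover
$p$ is flat, so $\E=[Y/Y_1]$ for the closed subgroupoid
\[Y_1=Y\times_\E Y\ \subset\ Y\times_\M Y\ \subset\ Y\times Z_1\times\PP^s.\]
Since $Y_1$ is flat of degree $b$ over $Y$, we obtain an embedding
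\[\iota:Y\hookrightarrow\PP^s\times Z\times\Hilb^b(Z_1\times\PP^s).\]
Its image determines $\E\to\M$. Embed the Hilbert scheme in a Grassmannian by
the forms of degree $b$ in the sections of $cH+\OO(1)$. The resulting very
ample class on the product pulls back to
\begin{equation}\label{class}
(b^2+1)(m\A+cH)+\det\B,
\end{equation}
which has bounded degree.

A {\em presentation} of the stable map consists of:
\begin{enumerate}
\item the curve $\iota(Y)$, for each $\E$;
\item a point $y\in Y$ above each special point;
\item for each split node, an isomorphism in $\M$ between the images of the two
points $y,y'$, inducing the identification of their gerbes;
\item for each nonsplit node $\BG$, the subgroup $G\subset\Aut(f(y))$, viewed
as a point of $\Hilb^{|G|}(Z_1)$.
\end{enumerate}
By the bounds above, these data vary in a scheme of finite type over $S$.

Impose the following constructible conditions. Each $Y$ is smooth, connected
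and embedded in $\PP^s$; each $Y_1$ is a subgroupoid of $Y\times_\M Y$; the
points $y$ have distinct images in $[Y/Y_1]$; the isomorphisms in (3) match the
stabilizers; and each $G$ in (4) is a subgroup containing the stabilizer of $y$
with index two. Stratify so that these stabilizers are flat and the type of
each node is constant. The points $y$ then define closed gerbes in $[Y/Y_1]$,
and \ref{pinching} produces a family of nodal maps.

Let $\Pi$ be the open locus where this family is an object of $\W$. Then
$\Pi\to\W$ is surjective, so $\W$ is of finite type. By Proposition \ref{val}
it is proper. Its diagonal is proper and affine, hence finite.

\section{Projectivity}\label{sec:proj}

Fix a geometric point $\Spec k\to S$. A {\em test curve} is a smooth connected
projective $k$-curve $B$ with a morphism to $\W$. Our inequalities are
homogeneous under finite covers of $B$, and we pass to such covers freely. The
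class of a fiber over $B$ is denoted by $F$.

After a cover, the family over $B$ is obtained by pinching stable families with
smooth generic fibers. To see this, extend the components of the normalized
generic fiber by properness, pinch them as in Proposition \ref{val}, and use
separatedness. We call these families the {\em pieces}. By \ref{bounds} they
belong to finitely many stacks $\W_{g',n'}(\M,d')$.

For a piece, let $Y$ be the surface of Lemma \ref{cover}. After a cover of $B$,
we may assume that its generic fiber is smooth and geometrically connected, and
has a rational point and semistable reduction. The same can be arranged for the
coarse space of the piece.

\begin{lem}\label{surface}
Let $\pi:Y'\to B$ be a smooth projective surface with such a generic fiber.
Then $\deg R\pi_*\OO_{Y'}\ge0$. If $\xi$ is a nef real class with
$a=\xi\cdot F>0$, then $K_{Y'/B}\cdot\xi\ge-\xi^2/a$.
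\end{lem}

\begin{proof}
In positive genus the relative canonical class of the minimal semistable model
is nef \cite{Szp}. This gives $K_{Y'/B}\cdot\xi\ge0$, and Noether's formula
gives the first assertion.

In genus zero $R\pi_*\OO_{Y'}=\OO_B$, and $Y'$ is an iterated blowup of a
$\PP^1$-bundle. Let $K_0$ be the relative canonical class of that bundle, and
let $E_i$ be the total exceptional classes. Write
$\xi=-\frac a2K_0+uF-\sum a_iE_i$. Since $K_0^2=0$ and $K_0\cdot F=-2$,
\[aK_{Y'/B}\cdot\xi+\xi^2=\sum a_i(a-a_i).\]
Both $E_i$ and $F-E_i$ are effective, so $0\le a_i\le a$.
\end{proof}

\begin{prp}\label{nef}
On the family over any test curve, $\LL+t_0H$ is nef. In particular $\A$ and
$\A-H$ are nef, and $\deg\kappa\ge0$.
\end{prp}

\begin{proof}
We may replace $\C$ by a piece. It is $\QQ$-factorial by Lemma \ref{lc}, so its
divisor classes can be identified with rational Cartier classes on its coarse
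space. Let $t>t_0$ and suppose that $L=\LL+tH$ is not nef. Take an ample class
$\alpha$, and $u>0$ such that $\xi=L+u\alpha$ is nef but not ample. By
\ref{bounds}, $\xi$ is positive on all vertical curves.

If $\xi^2=0$, then $L\cdot\xi=-u\,\alpha\cdot\xi<0$. But Lemma \ref{surface},
applied to a resolution of $Y$, gives $K_{Y/B}\cdot\xi\ge0$. By Lemma
\ref{cover} we get $(\omega_{\C/B}+(t_0-2)H)\cdot\xi\ge0$; in the
Deligne--Mumford case use the coarse space instead of $Y$. This implies
$L\cdot\xi\ge0$, a contradiction.

If $\xi^2>0$, there is an integral horizontal curve $\Gamma$ with
$\xi\cdot\Gamma=0$. Then $L\cdot\Gamma<0$, and $\Gamma^2<0$ by the Hodge index
theorem. These properties persist for the components of the preimage of
$\Gamma$ under a cover of $B$. So we may assume that $\Gamma$ is the image of a
section whose map to $\M$ lifts to $Z$. Its normalization is a gerbe $\BG$ over
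$B$, by \ref{gerbes}. Lemma \ref{cover} with $Y=B$ gives
\[\deg\omega_{\BG/B}\ge-(t_0-2)H\cdot\Gamma.\]
Whether or not $\Gamma$ is a marking, we have
\[\LL\cdot\Gamma\ge(\omega_{\C/B}+\Gamma)\cdot\Gamma\ge\deg\omega_{\BG/B}.\]
The last inequality is adjunction: the different is effective, as one checks on
charts \cite[Proposition 4.5]{Kol13}. Hence $L\cdot\Gamma\ge0$, again a
contradiction. Now let $t$ tend to $t_0$.
\end{proof}

\subsection{Coordinates and heights}
The {\em coordinates} of a presentation are the Chow points of the curves
$\iota(Y)$, the points $y\in\PP^s$, and the Hilbert points of the groups $G$ at
the {\em inseparable} nodes. They define a morphism $\Pi_k\to Q$ to a
projective $k$-scheme.

This morphism has finite fibers. Indeed, there are finitely many isomorphisms
between two geometric points of $\M$. At a separable nonsplit node, $G$ is
generated by the stabilizer of $y$ and one geometric point of $\Aut(f(y))$.

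The {\em height} of a $k(B)$-point of a polarized projective $k$-scheme is the
degree of the corresponding morphism from $B$. Below, $C$ denotes various
positive constants independent of the test curve and of $\ell$.

\begin{prp}\label{small}
Let $B$ be a test curve and let $\ell>\deg\kappa$ be rational. After a finite
cover of $B$, with $\ell$ multiplied by its degree, the generic fiber has a
presentation in which the Chow points and the points $y$ have height at most
$C\ell$. Moreover $H\cdot y\le C\ell$.
\end{prp}

\begin{proof}
The numbers $\A^2$ of the pieces are nonnegative and add up to $\deg\kappa$. So
we may assume that $\C$ is a piece. Let $p:Y\to\C$ be as above, and let
$\pi:Y'\to B$ be a resolution of $Y$. On $Y'$ the class $\A$ has square
$b\deg\kappa<b\ell$ and fiber degree $a\ge1$.

\step{Step 1: intersections with $\A$.}
Proposition \ref{nef} gives $0\le H\cdot\A\le\ell$, as well as
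$\Sigma\cdot\A\ge0$ and $(\omega_{\C/B}+\Sigma)\cdot\A\le\ell$. Lemma
\ref{cover} gives $\det\B\cdot\A\ge-C\ell$, and Lemma \ref{surface} gives
$K_{Y/B}\cdot\A\ge-C\ell$. Substituting in the equality of \eqref{RH}, we
obtain
\begin{equation}\label{three}
K_{Y/B}\cdot\A\le C\ell,\qquad\det\B\cdot\A\le C\ell,\qquad
\Sigma\cdot\A\le C\ell.
\end{equation}
The same bounds hold after any further cover of $B$.

\step{Step 2: small sections.}
Let $E=\pi_*\OO_{Y'}(m\A)$, a vector bundle of rank $s+1$. The sheaf
$R^1\pi_*\OO(m\A)$ is torsion. By Riemann--Roch, Lemma \ref{surface} and
\eqref{three},
\[\deg E\ge\tfrac12\,m\A\cdot(m\A-K_{Y'/B})\ge-C\ell.\]
If $L\subset E$ is a line subbundle, then $m\A-L$ is effective. Intersecting
with $\A$ gives $\deg L\le mb\deg\kappa$. This holds on every cover of $B$ as
well.

Put $\beta=mb\ell$. It follows that $\zeta=\OO(1)+\beta F$ is ample on the
bundle of lines in $E$. Cut a curve in that bundle by $s$ general members of a
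large multiple of $\zeta$. The degree of the tautological subbundle on it,
divided by its degree over $B$, is
\[-\OO(1)\cdot\zeta^s=\deg E-s\beta\ge-C\ell.\]
Such curves are Zariski dense. So after a cover of $B$ we find $s+1$
generically independent line subbundles $L_i\subset E$ of degree at least
$-C\ell$.

We may assume $\ell\ge1$. Choose a line bundle $L$ on $B$ with
$\deg L\le C\ell$ and $\deg(L+L_i)>0$ for all $i$. A multiple of each $L+L_i$
has a nonzero section, and we extract roots of these sections on a further
cover. We obtain $s+1$ sections on $Y$ of
\[D=m\A+L\]
which restrict to a basis on the generic fiber. We use this basis in the
presentation.

\step{Step 3: the points.}
After a cover, each $y$ is a section of $Y\to B$ contained in $p^*\Sigma$. By
nefness and \eqref{three},
\[H\cdot y\le\A\cdot y\le b\,\A\cdot\Sigma\le C\ell.\]
The height of $y$ in $\PP^s$ is at most $D\cdot y\le C\ell$.

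\step{Step 4: the Chow point.}
Off finitely many points of $Y$, the scheme $Y\times_\C Y$ is finite flat over
$Y$, with algebra $\B$. The forms of degree $b$ used in \ref{pres} pull back to
sections of $\B\otimes\OO(b(D+cH))$. The Pl\"ucker coordinates are their
exterior products. As in \eqref{class}, the map $\iota$ is therefore given by
sections of the Weil class
\[D'=(b^2+1)(D+cH)+\det\B,\]
and $D'\cdot\A\le C\ell$ by Step 1.

Choose $Y'$ so that $\iota$ extends to it, and let $\Theta$ be the pullback of
the hyperplane class. Since $\A$ is nef and comes from $Y$, we have
$\Theta\cdot\A\le D'\cdot\A$. The number $a'=\Theta\cdot F$ is bounded. The
class $a\Theta-a'\A$ is orthogonal to $F$, so its square is nonpositive by the
Hodge index theorem. Hence
\[\Theta^2\le(2a'/a)\,\Theta\cdot\A\le C\ell.\]
Finally $\Theta^2$ is the height of the Chow point: both count the fibers that
meet a general linear subspace of codimension two.
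\end{proof}

\begin{lem}\label{heights}
Let $Q$ and $T$ be projective $k$-schemes with ample classes $\eta_Q$ and
$\eta$. Let $\Gamma\subset Q\times T$ be constructible, with finite fibers over
$Q$. There is a constant $C$ such that $\deg_B\eta\le C\deg_B\eta_Q$ for every
complete curve $B\to Q\times T$ whose generic point lands in $\Gamma$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is irreducible. On its closure $\eta_Q$ is big, so
some $C\eta_Q-\eta$ is $\QQ$-effective. This settles the curves not contained
in the support of that divisor. The others are covered by noetherian induction.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

\step{Step 1: an inequality for ample classes.}
Let $T\to\W_k$ be a morphism from a projective scheme, quasi-finite on an open
subset $T^0$, and let $\eta$ be ample on $T$. Apply Lemma \ref{heights} to the
image of $\Pi\times_\W T^0$ in $Q\times T$.

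The Hilbert point of the group $G$ at a node has height
$\deg\OO_G+c|G|^2H\cdot y$. By Lemma \ref{degrees}, $\deg\OO_G$ does not depend
on the presentation. Use Proposition \ref{small} and let $\ell$ decrease to
$\deg\kappa$. For every test curve $B\to T$ meeting $T^0$ we get
\begin{equation}\label{key}
\deg\eta\le C\Bigl(\deg\kappa+\sum\max(0,\deg\OO_G)\Bigr),
\end{equation}
where the sum runs over the inseparable nodes of the generic fiber.

\step{Step 2: smooth generic fibers.}
By finite covers, Chow's lemma and noetherian induction, we can choose $T$ so
that $T^0\to\W_k$ is surjective. After a cover, every test curve then lifts to
$T$ and meets $T^0$. Let $\lambda$ be any rational line bundle on $\W_k$. Both
$C\eta+\lambda$ and $C\eta-\lambda$ are ample on $T$ for large $C$. So
\eqref{key} gives
\[|\deg\lambda|\le C\deg\kappa\]
on all test curves with smooth generic fiber. We apply this to $\mu$ and to the
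classes $\mu(\Sigma_i)$, on each of the finitely many stacks containing pieces.

\step{Step 3: the nodes.}
For an arbitrary test curve, \eqref{pinch} gives
$\mu=\mu(\tilde\C)-\mu(\tilde\N)+\mu(\N)$. By Step 2 and Lemma \ref{degrees},
\[\Bigl|\deg\mu+\sum\frac{\deg\OO_G}{|G|^2}\Bigr|\le C\deg\kappa,\]
where the sum now runs over all nodes of the generic fiber. Each $\OO_G$ is a
quotient of a pullback of $q^*q_*\OO_Z$. Hence
\[\deg\OO_G\ge-c\,|G|\,H\cdot y\ge-C\deg\kappa.\]
It follows that for large $C_0$ the class $\theta=C_0\kappa-\mu$ satisfies
\[\deg\theta\ge\deg\kappa\ge0,\qquad\deg\theta\ge\deg\OO_G/|G|^2\]
for every test curve and every node. So \eqref{key} becomes
\begin{equation}\label{final}
\deg\eta\le C\deg\theta.
\end{equation}
If $2$ is invertible or $\M$ is Deligne--Mumford, there are no inseparable
nodes, and \eqref{final} also holds with $\theta=\kappa$.

\step{Step 4: ampleness.}
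A multiple of $\theta$ descends to the coarse space $\mathbf W$ of $\W$, as in
\ref{conv}. Given an integral closed subspace of $\mathbf W_k$, of dimension
$r>0$, choose an integral projective $T\to\W_k$ generically finite onto it. The
class $\theta$ is nef on $T$, and \eqref{final} holds on general complete
intersection curves. Approximating $\theta$ by ample classes, we get
\[\theta^i\eta^{r-i}\le C\,\theta^{i+1}\eta^{r-i-1}\qquad(0\le i<r).\]
Thus $\theta^r\ge C^{-r}\eta^r>0$. By the Nakai--Moishezon criterion for proper
algebraic spaces \cite[Theorem 3.11]{Kol90}, $\theta$ is ample on
$\mathbf W_k$.

Ampleness is open on the base. Since $\kappa$ is nef on every fiber, ampleness
is preserved when $C_0$ increases. As $S$ is quasi-compact, every sufficiently
large $C_0$ works over all of $S$. This proves (2) and (3), and with them the
projectivity in (1). \qed

\section{Fibered varieties and twisted stable maps}

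\subsection{Twisted stable maps}
Let $\mathcal K$ be the category of balanced twisted stable maps to $\M$, in
the sense of \cite{AOV11}, with invariants $g,n,d$. A twisted curve is nodal,
and its log dualizing sheaf is the pullback of that of its coarse curve. So the
notions of genus and stability agree with ours, and $\mathcal K$ is a full
subcategory of $\W$.

It is open in $\W$. Indeed, tameness is an open condition on a proper family
\cite[\S3]{AOV08}, and being a twisted curve is an open condition on a flat
tame family \cite[Proposition 2.3]{AOV11}. Denote by $\overline{\mathcal K}$
its schematic closure. Over the open part of $S$ where $\M$ is tame,
$\mathcal K$ is proper by \cite[Theorem 4.3]{AOV11}, so there
$\overline{\mathcal K}=\mathcal K$. Taking $\M=\Mbar_{\gamma,\nu}$ and $n=0$ in
Theorem \ref{main}, we obtain:

\begin{cor}\label{surfaces}
Fix $\gamma,\nu,g,d$ with $2\gamma-2+\nu>0$. The stack of balanced stable
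fibered surfaces over $\ZZ$ is open and dense in a proper stack
$\overline{\mathcal K}$ with finite diagonal, whose objects are families of
stable $\nu$-pointed curves of genus $\gamma$ over nodal Deligne--Mumford
curves. Its coarse moduli space is projective over $\ZZ$, and $\kappa_3$ is
ample. Its restriction to $\QQ$ is the stack
$\mathcal F_g^d(\gamma,\nu)^{\mathrm{balanced}}$ of \cite{AV00}.
\end{cor}

The unbalanced stable fibered surfaces of \cite{AV00} are also objects of
$\W_{g,0}(\Mbar_{\gamma,\nu},d)$, to which Theorem \ref{main} applies.

\subsection{Plurifibered varieties}
Fix $\gamma_1,\dots,\gamma_r\ge2$. A {\em smooth plurifibered variety} over $T$
is a tower $X_r\to\dots\to X_1\to X_0=T$ in which $X_i\to X_{i-1}$ is a smooth
proper curve with geometrically connected fibers of genus $\gamma_i$.

Put $\M_r=\Mbar_{\gamma_r}$, and define by descending induction
\[\M_i=\W_{\gamma_i,0}(\M_{i+1},d_i).\]
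Here $d_i$ is measured by an ample line bundle on the coarse space of
$\M_{i+1}$, which Theorem \ref{main} supplies at each stage. By pulling back
the universal curves, an object of $\M_1(T)$ gives a tower
$\X_r\to\dots\to\X_1\to T$ of proper flat nodal curves. We call such an object
a {\em stable plurifibered variety}.

\begin{cor}\label{towers}
In every dimension $r$, the stable plurifibered varieties with invariants
$(\gamma_i,d_i)$ form a proper stack over $\ZZ$ with finite diagonal and
projective coarse moduli space. The smooth plurifibered varieties form an open
substack of the disjoint union of these stacks over all $(d_i)$.
\end{cor}

\begin{proof}
The first assertion is Theorem \ref{main}, applied $r-1$ times. A smooth tower
is a smooth curve $X_1\to T$ together with a map from $X_1$ to the stack of
smooth towers of length $r-1$. Such a map is stable, as $\gamma_1\ge2$. Having
a smooth source with trivial stabilizers is an open condition on a stable map,
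and so is landing in a given open substack. The second assertion follows by
induction.
\end{proof}

We close with two examples on the hypotheses of Theorem \ref{main}(3).

\begin{example}
Take $\M=\PP^2$, $H=\OO(1)$, $g=n=0$ and $d=1$. Then $\W$ is the dual plane. On
the universal line, $\LL+2H$ is a pullback from $\W$, so $\kappa_2=0$. Thus
$N_0=3$ cannot be lowered.
\end{example}

\begin{example}
Let $k$ have characteristic $2$, and let $\M=\mathrm B(\alpha_2\times\alpha_2)$.
Over $B=\PP^1$, let $G\subset\alpha_2\times\alpha_2$ be the Frobenius kernel of
the tautological line in $\mathbf G_a^2$. Take a smooth curve $X$ of genus two
with a point $y$, mapped to $\M$ by the trivial torsor. Pinch $X\times B$ along
the degree two map $\{y\}\times B\to\BG$.

We obtain a complete family of stable maps with one inseparable node. Its
fibers are pairwise nonisomorphic, since their stabilizers are different
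subgroups of $\alpha_2\times\alpha_2$. The class $\LL+NH$ pulls back to
$\omega_X+y$, so $\deg\kappa_N=0$ for every $N$. On the other hand
$\OO_G=\OO\oplus\OO(1)$, so $\deg\mu=-1/4$. Hence the term $\varepsilon\mu$ in
Theorem \ref{main}(2) cannot be omitted.
\end{example}

\begin{rem}
The Deligne--Mumford property in the theorem of \cite{AV00} cannot hold over
$\ZZ$ for any compactification: the Frobenius map
$\PP^1\to\PP^1=\Mbar_{0,4}$ already has infinitesimal automorphisms. We have
not determined which stable maps with wild source lie in
$\overline{\mathcal K}$.
\end{rem}

\end{document}
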